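\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\EE{\mathbb E}
\def\PP{\mathbb P}
\def\dist{\mathrm{dist}}

\begin{document}
\begin{center}
{\Large On Anderson models with Hilbert matrix hopping}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Anderson and Levitov predicted that hopping which decays like the inverse of the distance prevents localization in one dimension, however strong the disorder. We prove this for every Toeplitz matrix whose symbol has bounded variation and at least one jump, the Hilbert matrix being the basic example. After the addition of any i.i.d.\ potential with a density, such a matrix has almost surely no eigenvalue. If the matrix is real, the spectrum is purely singular continuous.
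\end{abstract}

\section{Introduction}

The Hermitian Hilbert matrix and the prolate matrix are the bounded operators on $\ell^2(\ZZ)$ with zero diagonal and off-diagonal entries
\begin{equation} \label{eq:examples}
T_{x,y}=\frac{i}{x-y} \qquad \text{and} \qquad T_{x,y}=\frac{\sin(\theta_0(x-y))}{x-y} \quad (0<\theta_0<\pi).
\end{equation}
Their symbols are a sawtooth and a step function, and their slow decay is caused by the jumps of these symbols. We consider the random operator
$$
H=T+V, \qquad T_{x,y}=t_{x-y}, \qquad t_n=\frac1{2\pi}\int_0^{2\pi} t(\theta)\,e^{-in\theta}\,d\theta,
$$
under two standing assumptions:
\begin{itemize}
\item the symbol $t$ is a real function of bounded variation on the circle;
\item $V$ is diagonal, and its entries $V_x$ are independent real random variables with a common density $\rho$.
\end{itemize}
No regularity or decay is required of $\rho$.

If $t_n=O(|n|^{-\alpha})$ with $\alpha>1$, strong disorder produces a basis of eigenvectors. The exponent $\alpha=1$ has long been expected to behave differently, as recalled in Section \ref{sec:survey}. In Section \ref{sec:new} we settle this question for the above class of operators. Theorem \ref{thm:pp} says that a single jump of $t$, however small, removes all eigenvalues of $H$. Theorem \ref{thm:ac} says that there is no absolutely continuous spectrum either when $T$ is real. It follows that a piecewise smooth symbol permits localization exactly when it is continuous (Corollary \ref{cor:1}), and that the prolate matrix with a random diagonal has purely singular continuous spectrum (Corollary \ref{cor:2}). The corresponding prediction in higher dimensions is not proved here.

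{\bf Notations.}
Scalar products are linear in the second variable, and $(\delta_x)$ is the canonical basis. We write
$$
G(z)=(H-z)^{-1}, \qquad G_{x,y}(z)=\langle \delta_x,G(z)\delta_y\rangle,
$$
and $\mu_x$ is the spectral measure of $H$ associated with $\delta_x$. The Toeplitz matrix with bounded symbol $m$ is denoted by $T(m)$, and $\Vert m\Vert_1=\frac1{2\pi}\int|m|$. For $S\subset\RR$, $|S|$ is its Lebesgue measure and $S^h=\{E:\dist(E,S)\le h\}$. A random operator is \emph{covariant} if shifting the potential conjugates it by the shift of $\ell^2(\ZZ)$. The letters $C,c$ denote positive constants which may depend on $t$; any other dependence is indicated.

\section{Known results and predictions} \label{sec:survey}

\subsection{Summable hopping}

Aizenman and Molchanov \cite{AM} proved localization at large disorder for long-range operators. A special case of their theorem is the following: if $\sum_n|t_n|^s<\infty$ for some $0<s<1$, and the $V_x$ are uniform on $[-\lambda,\lambda]$ with $\lambda$ large enough, then $H$ has almost surely pure point spectrum. This covers every exponent $\alpha>1$. For sufficiently fast decay, absolutely continuous spectrum can also be excluded by the trace class method of Simon and Spencer \cite{SS}. Neither result applies to \eqref{eq:examples}.

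\subsection{The prediction of Anderson and Levitov}

Anderson's original argument \cite{A}, in dimension $d=3$, requires the hopping to decay faster than $r^{-d}$, and he expected slow transport in the borderline case. Levitov \cite{L89,L90} argued that at this exponent a given site finds a resonant partner with comparable probability at each dyadic distance, so that no eigenvector can be localized. This picture underlies the physics literature on critical ensembles, such as the power-law banded matrices of \cite{MF} and the Calogero--Moser ensemble of \cite{BGS}. The latter is built from the first matrix in \eqref{eq:examples} and a random diagonal.

When the hopping is deterministic, counting resonances is not enough. The effective coupling between two sites is $t_{x-y}$ plus the contributions of all indirect paths, and these may cancel the direct term. Such a cancellation is in fact predicted for $t_n=1/|n|$, whose symbol is unbounded: see Deng, Kravtsov, Shlyapnikov and Santos \cite{DKSS}.

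On the rigorous side, Aizenman and Warzel \cite{AW13,AW16} turned resonance counting into criteria for continuous spectrum and applied them on trees. These criteria take as input lower bounds on the effective couplings at real energies. We know of no earlier proof that eigenvalues are absent for either matrix in \eqref{eq:examples}.

\subsection{Three classical tools} \label{sec:tools}

{\bf Rank one perturbations} (see \cite{SW}). Fix the potential outside a site $x$. For non-real $z$,
\begin{equation} \label{eq:rankone}
G_{x,x}(z)=\frac1{V_x-\sigma_x(z)}, \qquad G(z)\delta_x=\frac{\psi_x(z)}{V_x-\sigma_x(z)},
\end{equation}
where $\sigma_x$ and $\psi_x$ do not depend on $V_x$. Let $\mu_x^v$ be the measure $\mu_x$ for $V_x=v$. Then
\begin{equation} \label{eq:average}
\int_\RR \mu_x^v(B)\,dv=|B| \qquad \text{for every Borel set } B.
\end{equation}
If $E$ is an atom of $\mu_x^v$ and $v'\ne v$, then
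\begin{equation} \label{eq:atom}
\int\frac{d\mu_x^{v'}(\lambda)}{(\lambda-E)^2}<\infty, \qquad \int\frac{d\mu_x^{v'}(\lambda)}{\lambda-E}=\frac1{v'-v}.
\end{equation}

{\bf Wiener's theorem} (see \cite[Chapter I]{K}). The measure $dt$ has Fourier coefficients $2\pi i n\,t_n$. They are bounded, and the Ces\`aro means of their squared moduli tend to the sum of the squared jumps of $t$. So if $t$ has a jump, there is $a>0$ such that
\begin{equation} \label{eq:Y}
Y=\{n\ge2: n|t_n|\ge a\}
\end{equation}
has positive lower density. By partial summation, $\sum_{n\in Y}1/(n\log n)=\infty$.

{\bf Lavrentiev's theorem} (see \cite[Chapter VII]{GM}). Let $D$ be a Jordan domain whose boundary has length at most $M$. Suppose that any two boundary points $\zeta,\zeta'$ are joined by a boundary arc of length at most $M|\zeta-\zeta'|$. Let $\omega$ be the harmonic measure seen from a point of $D$ at distance at least $1/M$ from $\partial D$. There are $C,\kappa>0$, depending only on $M$, such that for all Borel sets $\Gamma\subset\partial D$,
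\begin{equation} \label{eq:lav}
\omega(\Gamma)\le C\,\mathrm{length}(\Gamma)^\kappa, \qquad \mathrm{length}(\Gamma)\le C\,\omega(\Gamma)^\kappa.
\end{equation}

\section{New results} \label{sec:new}

\subsection{Point spectrum of $H$}

\begin{thm} \label{thm:pp}
If $t(\theta+)\ne t(\theta-)$ for some $\theta$, then almost surely $H$ has no eigenvalue.
\end{thm}

\begin{rem}
We rule out the cancellation described above by analyticity in the energy. If eigenvalues exist, resonance counting makes $nG_{n,0}$ small on a real set of positive measure, for suitable large $n$. A commutator identity controls the same function in the cones over that set, uniformly down to the real axis. The function must then be small far from the axis, where it is close to $-nt_n/z^2$. This contradicts \eqref{eq:Y}.
\end{rem}

The proof uses six lemmas. The commutator of a Hilbert matrix with the position operator has rank one up to a diagonal term, a fact used by Preissmann and L\'ev\^eque \cite[Lemma 7]{PL} to study eigenvectors. We need a finite difference form of this commutator, valid for any symbol.

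For $k\in\RR$, let $U_k$ be multiplication by $e^{ikx}$, and put $w_k=t(\cdot+k)-t$. Since $U_k$ commutes with $V$,
\begin{equation} \label{eq:comm}
U_kH-HU_k=T(w_k)\,U_k.
\end{equation}
Put $m_k=|w_k|+|w_{-k}|$ and $q_k(f)=\langle f,T(m_k)f\rangle$. Bounded variation gives $\Vert m_k\Vert_1\le C|k|$. Since $U_k^*T(|w_k|)U_k=T(|w_{-k}|)$, the Cauchy--Schwarz inequality gives
\begin{equation} \label{eq:cs}
|\langle f,T(w_k)U_k\,g\rangle|\le q_k(f)^{1/2}\,q_k(g)^{1/2}.
\end{equation}

\begin{lem} \label{lem:1}
If $A$ is covariant and $\Vert A\Vert\le N$, then $\EE\,q_k(A\delta_x)\le CN^2|k|$. Moreover, for $\eta>0$,
\begin{equation} \label{eq:int}
\eta\int_\RR \EE\,q_k\big(G(E\pm i\eta)\delta_x\big)\,dE\le C|k|.
\end{equation}
\end{lem}

\begin{proof}
For a bounded covariant operator $B$, stationarity gives
$$
\EE\Vert B\delta_x\Vert^2=\sum_n\EE|B_{n,0}|^2=\sum_n\EE|B_{0,-n}|^2=\EE\Vert B^*\delta_0\Vert^2.
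$$
Take $B=T(\sqrt{m_k})A$. Then $\EE\,q_k(A\delta_x)=\EE\Vert A^*f\Vert^2$, where $f=T(\sqrt{m_k})\delta_0$ satisfies $\Vert f\Vert^2=\Vert m_k\Vert_1$. The first claim follows. For the second, use $\eta\int\Vert G(E\mp i\eta)f\Vert^2\,dE=\pi\Vert f\Vert^2$.
\end{proof}

\begin{lem} \label{lem:2}
Let $n\ge1$, $k=\pi/n$ and $\eta=\Im z>0$. Then
\begin{equation} \label{eq:pointwise}
2\,|G_{n,0}(z)|\le q_k\big(G(\bar z)\delta_n\big)^{1/2}\,q_k\big(G(z)\delta_0\big)^{1/2},
\end{equation}
and
\begin{equation} \label{eq:far}
\EE\,|G_{n,0}(z)|\le\frac{C}{n\eta^2}, \qquad
\EE\,\Big|G_{n,0}(z)+\frac{t_n}{(V_n-z)(V_0-z)}\Big|\le\frac{C}{n\eta^3}.
\end{equation}
\end{lem}

\begin{proof}
Write $G=G(z)$. By \eqref{eq:comm}, $GU_k-U_kG=G\,T(w_k)U_k\,G$. As $e^{ikn}=-1$, the $(n,0)$ entry of this identity is
\begin{equation} \label{eq:entry}
2G_{n,0}(z)=\langle G^*\delta_n,T(w_k)U_k\,G\delta_0\rangle.
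\end{equation}
Now \eqref{eq:cs} gives \eqref{eq:pointwise}, and Lemma \ref{lem:1} gives the first bound in \eqref{eq:far}.

If both copies of $G$ on the right of \eqref{eq:entry} are replaced by $G_0=(V-z)^{-1}$, the result is $-2t_n/((V_n-z)(V_0-z))$. The operator $G-G_0=-GTG_0$ is covariant and has norm at most $C\eta^{-2}$. By \eqref{eq:cs} and Lemma \ref{lem:1}, each of the two replacements causes an error of mean at most $C/(n\eta^3)$.
\end{proof}

We next define the real sets mentioned in the remark. For an integer $K\ge1$, let $\mathcal V_K$ be the set of $v\in[-K,K]$ such that
\begin{equation} \label{eq:VK}
\big|\{u\in[v-r,v+r]:\rho(u)<1/K\}\big|\le r/100 \qquad \text{for all } 0<r\le1/K.
\end{equation}
These sets are compact and increase with $K$. By Lebesgue's density theorem, their union carries the law of $V_0$.

If $E$ is real and $\int(\lambda-E)^{-2}d\mu_x(\lambda)<\infty$, the spectral theorem defines a vector $(H-E)^{-1}\delta_x\in\ell^2(\ZZ)$. We denote its coordinates by $G_{y,x}(E)$. Let $S_x$ be the random set of $E\in[-K,K]$ for which
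$$
|V_x|\le K, \qquad \int\frac{d\mu_x(\lambda)}{(\lambda-E)^2}\le K^2, \qquad G_{x,x}(E)=\frac1{V_x-v} \ \text{ for some } v\in\mathcal V_K\setminus\{V_x\}.
$$
The family $(S_x)$ is stationary and increases with $K$. On $S_x$ we have
\begin{equation} \label{eq:diag}
1/(2K)\le|G_{x,x}(E)|\le K.
\end{equation}

\begin{lem} \label{lem:3}
a) The set $S_x$ is compact. If $E'\in S_x\cap S_y$, where $x=y$ is allowed, and $|E-E'|\le3\eta$, then
\begin{equation} \label{eq:lip}
|G_{y,x}(E\pm i\eta)-G_{y,x}(E')|\le20K^2\eta.
\end{equation}
In particular $G_{x,y}(E')=\overline{G_{y,x}(E')}$.

b) If $H$ has an eigenvalue with positive probability, then $\EE|S_0|>0$ for some $K$.
\end{lem}

\begin{proof}
a) The condition $\int(\lambda-E)^{-2}d\mu_x\le K^2$ defines a closed set, by Fatou's lemma. On this set $G_{x,x}$ is $K^2$-Lipschitz, by Cauchy--Schwarz. The permitted values $1/(V_x-v)$ form a closed subset of $\RR$, so $S_x$ is compact.

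For $z=E\pm i\eta$ we have $|z-E'|\le4\eta$, so $|\lambda-E'|\le5|\lambda-z|$ for real $\lambda$. Hence $\Vert G(\bar z)\delta_y\Vert\le5K$, and \eqref{eq:lip} follows from
$$
G_{y,x}(z)-G_{y,x}(E')=(z-E')\,\langle G(\bar z)\delta_y,(H-E')^{-1}\delta_x\rangle.
$$

b) By stationarity, $\mu_0$ has an atom with positive probability. By Fubini's theorem, with positive probability the potential outside $0$ has the following property: $\mu_0^v$ has an atom for a set of $v\in\bigcup_K\mathcal V_K$ of positive measure. Fix such a potential and any value $v'$ of $V_0$, and let $B$ be the union over $K$ of the corresponding sets $S_0$. By \eqref{eq:atom}, $B$ contains every atom of $\mu_0^v$ for all $v\in\bigcup_K\mathcal V_K$ other than $v'$. Thus $|B|>0$ by \eqref{eq:average}, and monotone convergence gives the claim.
\end{proof}

The next lemma is the resonance count. The mechanism is that of \cite{L89,AW16}, but we use it only through a first moment, to obtain an upper bound.

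\begin{lem} \label{lem:4}
For every $K$,
$$
\sum_{n\ge1}\EE\int_{S_0\cap S_n}|G_{n,0}(E)|\,dE<\infty.
$$
\end{lem}

\begin{proof}
All constants in this proof depend only on $K$. Let $\mathsf G(z)$ be the $2\times2$ submatrix of $G(z)$ on the sites $0,n$. The Schur complement formula gives, for $\Im z>0$,
$$
\mathsf G(z)^{-1}=\mathrm{diag}(V_0,V_n)-\Sigma(z),
$$
where $\Sigma(z)$ does not depend on $V_0$ or $V_n$. The average of $\eta|G_{n,0}(E+i\eta)|^2$ over these two variables is therefore
$$
Q_n(E,\eta)=\eta\iint\frac{|\Sigma_{n,0}|^2\,\rho(u)\rho(v)\,du\,dv}{|(u-\Sigma_{0,0})(v-\Sigma_{n,n})-\Sigma_{0,n}\Sigma_{n,0}|^2}, \qquad \Sigma=\Sigma(E+i\eta).
$$
We claim that there are $c,c_0>0$ such that
\begin{equation} \label{eq:claim}
\liminf_{\eta\to0}Q_n(E,\eta)\ge c\,|G_{n,0}(E)| \qquad \text{if } E\in S_0\cap S_n \text{ and } 0<|G_{n,0}(E)|\le c_0.
\end{equation}
This suffices. Indeed,
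$$
\sum_{n\ge1}\EE\int Q_n(E,\eta)\,dE\le\eta\,\EE\int\Vert G(E+i\eta)\delta_0\Vert^2\,dE=\pi,
$$
so by Fatou's lemma the terms with $|G_{n,0}(E)|\le c_0$ contribute at most $\pi/c$. For each $E\in S_0$, the other terms have sum at most $K^2/c_0$, since $\sum_n|G_{n,0}(E)|^2\le K^2$.

To prove \eqref{eq:claim}, put $g=|G_{n,0}(E)|$. By \eqref{eq:diag}, if $c_0$ is small, the Hermitian matrix $\mathsf G(E)$ has an inverse of norm $O(1)$. By \eqref{eq:lip}, $\Sigma(E+i\eta)=\Sigma(E)+O(\eta)$ as $\eta\to0$, with $\Sigma(E)$ Hermitian. Write
$$
\alpha=\Sigma_{0,0}(E), \qquad \beta=\Sigma_{n,n}(E), \qquad \tau=|\Sigma_{n,0}(E)|.
$$
Inverting $\mathsf G(E)$ gives
$$
\tau\asymp g, \qquad \alpha=V_0-\frac1{G_{0,0}(E)}+O(g^2), \qquad \beta=V_n-\frac1{G_{n,n}(E)}+O(g^2).
$$
So for small $c_0$ we have $3\tau\le1/K$, and both $\alpha$ and $\beta$ lie within $\tau$ of $\mathcal V_K$. By \eqref{eq:VK}, the set $\{\rho<1/K\}$ meets each of $[\alpha-2\tau,\alpha+2\tau]$ and $[\beta-2\tau,\beta+2\tau]$ in measure at most $3\tau/100$.

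For $\eta\le\tau$, restrict the integral defining $Q_n$ to
$$
v=\beta+b, \qquad u=\alpha+\frac{\tau^2}{b}+s, \qquad \tau\le b\le2\tau, \quad |s|\le\eta.
$$
This change of variables preserves area, and $|\partial u/\partial b|\ge1/4$. For each $s$, we thus have $\rho(u)\rho(v)\ge K^{-2}$ outside a set of $b$ of measure at most $15\tau/100$. On the whole region, the determinant in the denominator equals
$$
\Big(\frac{\tau^2}{b}+O(\eta)\Big)\big(b+O(\eta)\big)-\tau^2+O(\tau\eta)=O(\tau\eta).
$$
Also $|\Sigma_{n,0}(E+i\eta)|\ge\tau/2$ for small $\eta$. Hence
$$
Q_n(E,\eta)\ge c\,\eta\cdot\eta\tau\cdot\frac{\tau^2}{\tau^2\eta^2}=c\,\tau,
$$
which proves \eqref{eq:claim}.
\end{proof}

The first bound in \eqref{eq:far} deteriorates as $\eta\to0$. In the cones over $S_0\cap S_n$ this loss can be removed.

\begin{lem} \label{lem:5}
Let $n\ge1$ and $S=S_0\cap S_n$. For $0<\eta\le1/(80K^3)$,
$$
\EE\int_{S^{3\eta}}|G_{n,0}(E+i\eta)|\,dE\le\frac{C_K}{n}.
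$$
\end{lem}

\begin{proof}
Let $E\in S_x^{3\eta}$ and $z=E\pm i\eta$. By \eqref{eq:diag} and \eqref{eq:lip},
$$
1/(4K)\le|G_{x,x}(z)|\le2K,
$$
and $\sigma_x(z)=V_x-1/G_{x,x}(z)$ lies within $160K^4\eta$ of some $v\in\mathcal V_K$. By \eqref{eq:VK}, $\int_{v-\eta}^{v+\eta}\rho\ge\eta/K$. Consequently
$$
\eta\int\frac{\rho(u)\,du}{|u-\sigma_x(z)|^2}\ge c_K.
$$
Let $\EE_x$ denote the average over $V_x$ alone. By \eqref{eq:rankone},
$$
q_k\big(G(z)\delta_x\big)\le4K^2\,q_k\big(\psi_x(z)\big)\le C_K\,\eta\,\EE_x\,q_k\big(G(z)\delta_x\big).
$$
Integrating and applying \eqref{eq:int}, we get
$$
\EE\int_{S_x^{3\eta}}q_k\big(G(E\pm i\eta)\delta_x\big)\,dE\le C_K|k|.
$$
Take $k=\pi/n$ and $x=0,n$, and conclude by \eqref{eq:pointwise} and Cauchy--Schwarz.
\end{proof}

The last lemma is deterministic. It is a quantitative version of the cone construction in Privalov's uniqueness theorem (see \cite[Chapter VI]{GM}).

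\begin{lem} \label{lem:6}
For $R\ge1$ there are $C_R,\kappa>0$, depending only on $R$, with the following property. Let $S\subset[-R,R]$ be compact and non-empty, let $0<\varepsilon<h\le1$, and let $F$ be holomorphic in the upper half-plane. Suppose that $0<\Lambda_1\le1\le\Lambda_2,\Lambda_3$, that
$$
\int_S|F(E+i\varepsilon)|\,dE\le\Lambda_1, \qquad
\int_{\varepsilon/2}^{2h}\int_{S^{3\eta}}|F(E+i\eta)|\,dE\,\frac{d\eta}{\eta}\le\Lambda_2,
$$
and that $|F|\le\Lambda_3$ on the rectangle $|\Re z|\le2R$, $h\le\Im z\le5R$. Then
$$
\log|F(4iR)|\le C_R+\Big(\frac{|S|}{C_R}\Big)^{1/\kappa}\log\Lambda_1+C_R\,|S^h\setminus S|^\kappa\log\Lambda_2+\log\Lambda_3.
$$
\end{lem}

\begin{proof}
Put $\phi(E)=\max(\varepsilon,\dist(E,S))$ and
$$
D=\{E+i\eta:\ |E|<2R,\ \phi(E)<\eta<5R\}.
$$
On $[-2R,2R]$, the function $\phi$ is $1$-Lipschitz and at most $3R$. Hence \eqref{eq:lav} holds for the harmonic measure $\omega$ of $D$ seen from $4iR$, with constants depending only on $R$.

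Let $\Gamma_1$ and $\Gamma_2$ be the parts of the graph of $\phi$ over $S$ and over $S^h\setminus S$. The rest of $\partial D$ lies in the rectangle where $|F|\le\Lambda_3$. The length of $\Gamma_1$ is $|S|$, and that of $\Gamma_2$ is at most $\sqrt2\,|S^h\setminus S|$.

For $\zeta=\xi+i\phi(\xi)\in\Gamma_2$, consider the disc with centre $\zeta$ and radius $\phi(\xi)/2$. Each point $E+i\eta$ of this disc satisfies
$$
\varepsilon/2\le\eta\le\tfrac32\phi(\xi)\le2h, \qquad E\in S^{3\eta}, \qquad |E-\xi|\le\eta.
$$
By the mean value inequality, $|F(\zeta)|$ is at most $9/\pi$ times the integral of $|F|\eta^{-2}$ over the disc. Integration in $\xi$ gives $\int_{\Gamma_2}|F|\,|d\zeta|\le9\Lambda_2$.

Whenever $\Gamma\subset\partial D$ and $\int_\Gamma|F|\,|d\zeta|\le\Lambda$, Markov's inequality and \eqref{eq:lav} give
$$
\int_\Gamma\log|F|\,d\omega\le\omega(\Gamma)\log\Lambda+\int_0^\infty\omega\big(\Gamma\cap\{|F|>\Lambda e^u\}\big)\,du\le\omega(\Gamma)\log\Lambda+C/\kappa.
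$$
Apply this to $\Gamma_1$ and $\Gamma_2$ in the inequality $\log|F(4iR)|\le\int_{\partial D}\log|F|\,d\omega$. Finally, use \eqref{eq:lav} to bound $\omega(\Gamma_1)$ from below and $\omega(\Gamma_2)$ from above.
\end{proof}

{\em Proof of Theorem \ref{thm:pp}.}
Suppose that $H$ has an eigenvalue with positive probability, and fix $K$ as in Lemma \ref{lem:3}.b). The shift on the i.i.d.\ potential is mixing, so by dominated convergence
$$
\EE|S_0\cap S_n|\longrightarrow s:=\int_{-K}^K\PP(E\in S_0)^2\,dE>0 \qquad (n\to\infty).
$$
Write $S=S_0\cap S_n$ and $F=nG_{n,0}$. As $|S|\le2K$, for all large $n$ we have
\begin{equation} \label{eq:p}
\PP(|S|\ge s/2)\ge p:=s/(8K).
\end{equation}
By Lemma \ref{lem:4} and the divergence of $\sum_{n\in Y}1/(n\log n)$, infinitely many $n\in Y$ satisfy
\begin{equation} \label{eq:small}
\EE\int_S|F(E)|\,dE\le\frac1{\log n}.
\end{equation}
We consider only large $n$ of this kind, and put $\varepsilon=n^{-2}$. From the event in \eqref{eq:p} we remove five events, each of probability at most $p/6$. The parameters $R,h$ and all constants below are independent of $n$.

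\smallskip
(i) If $S\ne\emptyset$, then $|V_0|,|V_n|\le K$. For $R\ge K$, it follows that
$$
\frac{n|t_n|}{|V_n-4iR|\,|V_0-4iR|}\ge\frac a{17R^2}.
$$
By \eqref{eq:far} and Markov's inequality, we then have $|F(4iR)|\ge a/(34R^2)$ outside an event of probability at most $C/(aR)$. Fix $R\ge K$ so that this probability is at most $p/6$. With the constants of Lemma \ref{lem:6}, put $\gamma=(s/(2C_R))^{1/\kappa}$.

\smallskip
(ii) We have $S^h\setminus S\subset(S_0^h\setminus S_0)\cup(S_n^h\setminus S_n)$, so
$$
\EE|S^h\setminus S|\le2\,\EE|S_0^h\setminus S_0|.
$$
The right side does not depend on $n$, and tends to $0$ with $h$ because $S_0$ is compact. Fix $h\le1/(160K^3)$ so that $C_R|S^h\setminus S|^\kappa\le\gamma/2$ outside an event of probability at most $p/6$.

\smallskip
(iii) By \eqref{eq:small} and \eqref{eq:lip},
$$
\EE\int_S|F(E+i\varepsilon)|\,dE\le\frac1{\log n}+\frac{40K^3}{n}.
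$$
Outside an event of probability at most $p/6$, we may therefore take $\Lambda_1=C/\log n$ in Lemma \ref{lem:6}.

\smallskip
(iv) By Lemma \ref{lem:5}, the double integral in Lemma \ref{lem:6} has mean at most $C_K\log(4h/\varepsilon)$. Outside an event of probability at most $p/6$, we may take $\Lambda_2=C\log n$.

\smallskip
(v) By \eqref{eq:far} and the mean value inequality on discs of radius $h/2$, the supremum of $|F|$ on the rectangle in Lemma \ref{lem:6} has bounded mean. Outside an event of probability at most $p/6$, we may take $\Lambda_3=C$.

\smallskip
An event of probability at least $p/6$ remains. On it, Lemma \ref{lem:6} gives
$$
\log\frac a{34R^2}\le C-\gamma\log\log n+\frac\gamma2\log\log n,
$$
which is false for large $n$. \hfill$\square$

\subsection{Absolutely continuous spectrum of $H$}

\begin{thm} \label{thm:ac}
If all $t_n$ are real, then almost surely $H$ has no absolutely continuous spectrum.
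\end{thm}

We first show that wave packets move at most ballistically, and that distant entries of the Green function are small in measure.

\begin{lem} \label{lem:7}
For $s\in\RR$ and $L>0$,
$$
\EE\sum_{|n|\ge L}|\langle\delta_n,e^{-isH}\delta_0\rangle|^2\le\frac{C|s|}{L}.
$$
\end{lem}

\begin{proof}
Put $f_s=e^{-isH}\delta_0$. By \eqref{eq:comm} and \eqref{eq:cs}, the derivative in $s$ of $\langle f_s,U_kf_s\rangle$ has modulus at most $q_k(f_s)$. Lemma \ref{lem:1} gives
$$
\EE\sum_n(1-\cos kn)\,|f_s(n)|^2\le C|ks|.
$$
Average over $0\le k\le2/L$. For $|n|\ge L$, the average of $1-\cos kn$ is at least $1/2$.
\end{proof}

\begin{lem} \label{lem:8}
Suppose that all $t_n$ are real, and let $K>0$. As $|n|\to\infty$ and $\eta\to0$ jointly, $G_{n,0}(E+i\eta)\to0$ in measure for $dE\,d\PP$ on $\{|E|\le K\}$.
\end{lem}

\begin{proof}
Replace $V_n$ by an independent copy $V_n'$, and let $G'$ be the new resolvent. Since $G_{0,n}=G_{n,0}$, the resolvent identity gives
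\begin{equation} \label{eq:influence}
G_{n,0}^2=(G_{0,0}-G'_{0,0})\,\Big(G_{n,n}+\frac1{V_n'-V_n}\Big).
\end{equation}
As $\eta\to0$, $G_{0,0}(E+i\eta)$ converges almost everywhere to a finite limit. By stationarity, the last factor in \eqref{eq:influence} is thus bounded in measure, uniformly in $n$ and in small $\eta$.

Like any measurable function, the limit $G_{0,0}(E+i0)$ can be approximated in measure by functions of $E$ and finitely many $V_x$. Such a function is unchanged by the replacement when $|n|$ is large. The two potentials have the same law, so $G_{0,0}-G'_{0,0}\to0$ in measure.
\end{proof}

{\em Proof of Theorem \ref{thm:ac}.}
Let $P$ be the projection onto the absolutely continuous subspace of $H$; it is covariant. For $0<\eta\le1$, put
$$
A=\frac\eta\pi\big((H-E)^2+\eta^2\big)^{-1}, \qquad B=AP.
$$
We have $0\le B\le A\le1/(\pi\eta)$ and $2\pi\eta\int A^2\,dE=I$. Hence
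\begin{equation} \label{eq:mass}
\EE\Vert P\delta_0\Vert^2=2\pi\eta\,\EE\int\sum_n|B_{n,0}|^2\,dE.
\end{equation}
We split the right side into three parts, using large parameters $M$ and $K$.

\smallskip
(i) {\em The terms with $|n|>M/\eta$.} Since $A=\frac1{2\pi}\int e^{-\eta|s|}e^{-is(H-E)}\,ds$, Plancherel's theorem and Lemma \ref{lem:7} give
$$
2\pi\eta\,\EE\int\sum_{|n-x|\ge L}|A_{n,x}|^2\,dE\le\eta\int e^{-2\eta|s|}\,\frac{C|s|}{L}\,ds\le\frac{C}{\eta L}.
$$
Write $P\delta_0=\sum_{|x|\le N}P_{x,0}\,\delta_x+r_N$. For $M\ge2N$, Cauchy--Schwarz bounds this part of \eqref{eq:mass} by
$$
2\,\EE\Vert r_N\Vert^2+C(2N+1)/M.
$$
Choosing first $N$ and then $M$ large makes it arbitrarily small, uniformly in $\eta$.

\smallskip
(ii) {\em The terms with $|E|>K$, or $B_{0,0}>K$, or $B_{n,n}>K$.} We have $\sum_n|B_{n,0}|^2\le B_{0,0}/(\pi\eta)$. By stationarity and the symmetry $|B_{n,0}|=|B_{0,n}|$, these terms contribute at most
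$$
4\,\EE\int B_{0,0}\,\mathbf 1_{\{|E|>K\text{ or }B_{0,0}>K\}}\,dE.
$$
The function $B_{0,0}$ is the Poisson integral of the density of the absolutely continuous part of $\mu_0$, so it converges in $L^1(dE\,d\PP)$ as $\eta\to0$. The upper limit of the last expression as $\eta\to0$ is therefore arbitrarily small for large $K$.

\smallskip
(iii) {\em The remaining terms.} Here $|B_{n,0}|\le K$, because $B\ge0$. Their contribution is at most
\begin{equation} \label{eq:rest}
2\pi\eta\sum_{|n|\le M/\eta}\EE\int_{-K}^K\min(|B_{n,0}|,K)^2\,dE.
\end{equation}
As $H$ is real, $A_{n,0}=\pi^{-1}\Im G_{n,0}(E+i\eta)$. As $A-B\ge0$,
$$
|B_{n,0}|\le|G_{n,0}(E+i\eta)|+(A-B)_{0,0}^{1/2}\,(A-B)_{n,n}^{1/2}.
$$
The diagonal entries of $A-B$ are identically distributed Poisson integrals of singular measures, so they tend to $0$ almost everywhere. Together with Lemma \ref{lem:8}, this shows that the bounded summands in \eqref{eq:rest} tend to $0$ as $|n|\to\infty$ and $\eta\to0$. There are at most $2M/\eta+1$ of them, so \eqref{eq:rest} tends to $0$ with $\eta$.

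\smallskip
It follows that $\EE\Vert P\delta_0\Vert^2=0$. By stationarity, $P=0$ almost surely. \hfill$\square$

\subsection{Piecewise smooth symbols and the classical matrices}

\begin{cor} \label{cor:1}
Let $t$ be piecewise $C^2$, and let the $V_x$ be uniform on $[-\lambda,\lambda]$. If $t$ has no jump, then for large $\lambda$ the spectrum of $H$ is almost surely pure point. If $t$ has a jump, then for every $\lambda>0$ it is almost surely purely continuous.
\end{cor}

\begin{proof}
In the first case $t_n=O(n^{-2})$, and the theorem of \cite{AM} applies with $s=2/3$. The second case is Theorem \ref{thm:pp}.
\end{proof}

\begin{cor} \label{cor:2}
Let $g\ne0$ be real. For either matrix $T$ in \eqref{eq:examples}, the operator $gT+V$ has almost surely purely continuous spectrum. For the prolate matrix, the spectrum is almost surely purely singular continuous. Both statements remain true if the discrete Laplacian is added.
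\end{cor}

\begin{proof}
The symbols are $\theta-\pi$ on $(0,2\pi)$ and $\pi\mathbf 1_{[-\theta_0,\theta_0]}-\theta_0$ on $(-\pi,\pi)$. Both have bounded variation and a jump, and the second is even. Multiplying by $g$ and adding $2\cos\theta$ preserves these properties, so Theorems \ref{thm:pp} and \ref{thm:ac} apply.
\end{proof}

In particular, a translation invariant perturbation of arbitrarily small norm removes every eigenvalue of the usual one-dimensional Anderson model. By the RAGE theorem, Theorem \ref{thm:pp} also gives delocalization in the dynamical sense: almost surely, for every $f\in\ell^2(\ZZ)$ and every site $x$,
$$
\lim_{L\to\infty}\frac1L\int_0^L|\langle\delta_x,e^{-isH}f\rangle|^2\,ds=0.
$$

Two questions are left open by these arguments. For non-real hopping, the proof of Lemma \ref{lem:8} controls only the product $G_{n,0}G_{0,n}$, so it does not show that the spectrum is singular. In dimension $d\ge2$, the proof of Theorem \ref{thm:pp} would require Lemma \ref{lem:5} with $|n|^{-d}$ in place of $1/n$, which a single commutator does not provide.

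\end{document}
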